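\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\dbar}{\overline{\partial}}

\begin{document}
\title[Bergman projection and corners]{The Bergman projection in $L^p$ for domains with corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D\subset\C^n$ be a bounded domain cut out by finitely many strongly pseudoconvex hypersurfaces of class $C^2$. If the complex normals of the faces are linearly independent at every corner, we prove that the Bergman projection $B$ and the operator $|B|$ are bounded on $L^p(D)$ for $1<p<\infty$. For arbitrary corners $B$ is bounded when $p$ is near $2$. No more is true in general: for each $p\neq2$ there is a transversal intersection of two Euclidean balls, of sufficiently high dimension, on which $B$ is unbounded in $L^p$.
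\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the $L^p$ theory of the Bergman projection on domains whose boundary consists of several strongly pseudoconvex faces. Such domains arise as soon as one intersects two strongly pseudoconvex domains, for instance to localize a problem.

We call a bounded domain $D\subset\C^n$ \emph{piecewise strongly pseudoconvex of class $C^2$} if there are real functions $\rho_1,\dots,\rho_N\in C^2(\C^n)$ such that
\[
D=\{\rho_j<0\text{ for all }j\},\qquad \overline D=\{\rho_j\le0\text{ for all }j\},
\]
and such that, at each point of the \emph{face} $S_j=\overline D\cap\{\rho_j=0\}$, the differential $d\rho_j$ is nonzero and the complex Hessian of $\rho_j$ is positive definite. The corners of $D$ are \emph{transversal} if, for each $\zeta\in bD$, the forms $d\rho_j(\zeta)$ with $\zeta\in S_j$ are linearly independent over $\R$. They are \emph{generic}, in the terminology of \cite{CV}, if the corresponding forms $\partial\rho_j(\zeta)$ are linearly independent over $\C$. For example, the intersection of the ellipsoids $\sum\alpha_l|z_l|^2<1$ and $\sum\beta_l|z_l|^2<1$ has generic corners when $\alpha_l\ne\beta_l$ for all $l$, and so do its small $C^2$ perturbations.

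The $L^p$ regularity of the Bergman projection is well understood in the following situations, among others.
\begin{enumerate}
\item[(a)] $D$ is smooth and is strongly pseudoconvex \cite{F}, \cite{PS}, pseudoconvex of finite type in $\C^2$ \cite{NRSW}, or convex of finite type \cite{MS}.
\item[(b)] $D$ is strongly pseudoconvex of class $C^2$, by a theorem of Lanzani and Stein \cite{LS}. Weighted and endpoint versions under somewhat more smoothness are in \cite{WW}, \cite{SW}.
\item[(c)] $D$ has a single strictly plurisubharmonic defining function, with nondegenerate critical points on the boundary \cite{EL}.
\item[(d)] $D$ is non-smooth but has a special structure, as for planar domains \cite{LS1}, products of the above, and certain quotients of the ball \cite{CM}.
\end{enumerate}

For domains with corners, the $\dbar$-equation has been studied at length. Range and Siu \cite{RS} obtained uniform estimates, Menini \cite{Me} obtained $L^p$ estimates, and Michel and Shaw \cite{MiS} proved subellipticity of the $\dbar$-Neumann problem. Much less is known about the Bergman projection. The closest work is that of Barrett and Vassiliadou \cite{BV}, who analyzed the kernel and its regularity for the intersection of two balls in $\C^2$, using the symmetries of that domain. To our knowledge the question of $L^p$ boundedness for general piecewise strongly pseudoconvex domains has remained open, even when the faces are smooth. Our main result answers it, and shows that the answer depends on the complex geometry of the corners.

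\medskip
\noindent\textbf{Theorem.} \emph{Let $D\subset\C^n$ be piecewise strongly pseudoconvex of class $C^2$, with generic corners. Then the Bergman projection $B$ of $D$ is bounded on $L^p(D)$ for $1<p<\infty$. The conclusion is false if the corners are only assumed to be transversal, already for an intersection of two balls in $\C^3$.}
\medskip

We start from the idea of \cite{LS}, which builds on work of Kerzman and Stein \cite{KS} and Ligocka \cite{L}. One smooths the coefficients of the Levi polynomial and constructs from it an explicit reproducing operator $T$, dominated by a positive comparison operator. An algebraic identity then reduces the study of $B$ to the inversion of $I+A$, where $A=T^*-T$. In \cite{LS} the inversion is achieved by splitting $A$ into a small part and a part with continuous kernel.

At a corner we have no such splitting. Where the distance to one face is about the square root of the distance to another, $D$ resembles a Siegel domain cut by a half-space, and we know of no explicit reproducing kernel that is nearly symmetric there. What replaces smallness is the following. If $I+A$ were not invertible on a suitable weighted $L^\infty$ space, a rescaling would produce a limit domain and a nontrivial solution of a limit equation. When the corners are generic, the limit equation is invariant under a group of real translations. After localization in the dual frequencies, skew-symmetry alone forces the solution to vanish. The precise statement is Lemma \ref{L:key}.

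The general scheme of rescaling followed by a uniqueness theorem is borrowed. It appears in Pinchuk's scaling method \cite{P}, in Simon's proof of the Schauder estimates \cite{Si}, and in the theory of limit operators \cite{RRS}.

We obtain three further results. With generic corners the operator $|B|$, whose kernel is the modulus of the Bergman kernel, is also bounded on $L^p$. With no hypothesis on the corners, $B$ is bounded for $p$ in an open interval around $2$. Finally, that interval cannot be chosen independently of the domain: for a suitable intersection of two equal balls in $\C^n$ its length is $O(n^{-1/2})$.

\section{The Levi polynomials of the faces}

\subsection{Preliminaries}
Until Section \ref{S:skew} we assume nothing about the corners. We write
\[
\delta_j=-\rho_j,\qquad \delta=\delta_1\cdots\delta_N,\qquad \delta_*=\min_j\delta_j,
\]
and $\langle\eta,\xi\rangle=\sum\eta_a\xi_a$ for the action of a $(1,0)$-form on a vector. The space of holomorphic functions in $L^p(D)$ is denoted by $\vartheta L^p(D)$.

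As in \cite{LS}, choose smooth functions $\tau^j_{ab}$ that are within $\epsilon_0$ of $\partial^2\rho_j/\partial w_a\partial w_b$ on $\overline D$. Let $\chi=\chi(|w-z|)$ be a smooth cutoff, with $0\le\chi\le1$, equal to $1$ for $|w-z|\le\mu/2$ and to $0$ for $|w-z|\ge\mu$. Define
\begin{align*}
\eta_j(z,w)&=\chi\Big(\partial\rho_j(w)-\frac12\sum_{a,b}\tau^j_{ab}(w)(w_b-z_b)\,dw_a\Big)
+(1-\chi)\sum_a(\overline w_a-\overline z_a)\,dw_a,\\
g_j(z,w)&=\langle\eta_j(z,w),w-z\rangle+\delta_j(w).
\end{align*}
These are $C^1$ in $w$, smooth in $z$, and holomorphic in $z$ for $|z-w|<\mu/2$.

Let $g_j^0$ be the function obtained by putting $\chi\equiv1$, so that $g_j=\chi g_j^0+(1-\chi)(|w-z|^2+\delta_j(w))$. Suppose $\epsilon_0$ and $\mu$ are small, $w\in\overline D$, and $|z-w|\le\mu$. If $w$ lies in a fixed small neighborhood of $S_j$, Taylor's formula gives
\[
2\Re g^0_j\ge\delta_j(z)+\delta_j(w)+c|w-z|^2 .
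\]
For the remaining $w$, the number $\delta_j(w)$ is bounded below, and so $\Re g_j^0\ge c$. We now fix $\epsilon_0$ and $\mu$ for good. It follows that
\begin{equation}\label{E:re}
\Re g_j(z,w)\gtrsim\delta_j(z)+\delta_j(w)+|w-z|^2,\qquad z,w\in\overline D .
\end{equation}

Let $U$ be a bounded neighborhood of $\overline D$, and put $D^+=\{z\in U:\rho_j(z)<c_0\text{ for all }j\}$. If $c_0>0$ is small, then $\overline D\subset D^+\Subset U$, the set $D^+$ is pseudoconvex, and
\begin{equation}\label{E:far}
\Re g_j(z,w)\ge c\quad\text{for }z\in\overline{D^+},\ w\in\overline D,\ |z-w|\ge\mu/4 .
\end{equation}

\subsection{Size estimates}
For $z,w\in\overline D$ we have
\begin{equation}\label{E:exp}
g_j(z,w)=\delta_j(w)+\langle\partial\rho_j(z),w-z\rangle+O(|w-z|^2).
\end{equation}
Together with \eqref{E:re} this gives
\begin{equation}\label{E:size}
|g_j(z,w)|\approx\delta_j(z)+\delta_j(w)+|\langle\partial\rho_j(z),w-z\rangle|+|w-z|^2\approx|g_j(w,z)| .
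\end{equation}

To combine the faces, for $s=(s_1,\dots,s_N)$ with $s_j>0$ we put $s_*=\min s_j$ and
\[
Q_z(s)=\{\xi\in\C^n:\ |\xi|^2\le s_*,\ \ |\langle\partial\rho_j(z),\xi\rangle|\le s_j\text{ for all }j\}.
\]
This set is convex and balanced. We denote its volume by $V_z(s)$.

\begin{proposition}\label{P:Q}
Let $z,w\in\overline D$.
\begin{enumerate}
\item[(a)] If $R\ge1$ and $s_j\le Rr_j$ for all $j$, then $V_z(s)\le R^{2n}V_z(r)$.
\item[(b)] If $|z-w|^2\lesssim s_*$, then $V_z(s)\approx V_w(s)$.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (a), $Q_z(s)\subset RQ_z(r)$. In case (b), $|\langle\partial\rho_j(z)-\partial\rho_j(w),\xi\rangle|\lesssim s_*$ whenever $|\xi|^2\le s_*$. So each of $Q_z(s)$ and $Q_w(s)$ lies in a fixed multiple of the other.
\end{proof}

\section{A substitute for the Bergman projection}

\subsection{The Cauchy-Fantappi\`e operator}
We use the weighted formulas of Berndtsson and Andersson \cite{BA}, in the formalism of \cite{A}, with one weight for each face. All forms are in the variable $w$. Let $\iota$ be contraction with $\sum(w_a-z_a)\partial/\partial w_a$, and let $\nabla=\iota-\dbar_w$. This is an antiderivation, and $\nabla^2=0$. Set
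\[
\gamma_j=1-\nabla\Big(\frac{\eta_j}{g_j}\Big)
=\frac{\delta_j(w)+\dbar_w\eta_j}{g_j}-\frac{\dbar_wg_j\wedge\eta_j}{g_j^2}.
\]
The scalar part of $\gamma_j$ is $\delta_j(w)/g_j$, which equals $1$ at $w=z$. With $L=2n+1$, define
\[
\gamma=\gamma_1^L\wedge\dots\wedge\gamma_N^L,\qquad T(z,w)\,dV(w)=(2\pi i)^{-n}\gamma_{n,n},
\]
where the subscript indicates the component of that bidegree. We use the same letter for a kernel and its operator, so $Tf(z)=\int_DT(z,w)f(w)\,dV(w)$.

\begin{proposition}\label{P:rep}
If $h\in\vartheta L^1(D)$, then $Th=h$.
\end{proposition}

\begin{proof}
Fix $z\in D$. Let
\[
\omega=\sum_a\frac{\overline w_a-\overline z_a}{|w-z|^2}\,dw_a,\qquad
\mathcal U=\sum_{q=1}^n\omega\wedge(\dbar\omega)^{q-1}.
\]
Then $\nabla\mathcal U=1$ for $w\ne z$, and $\omega\wedge(\dbar\omega)^{n-1}$ has integral $(2\pi i)^n$ over each sphere centered at $z$.

Suppose for the moment that the forms $\eta_j/g_j$ are replaced by smooth $(1,0)$-forms. Then $\nabla\gamma=0$, so $h\gamma_{n,n}=-d\big(h\,(\mathcal U\wedge\gamma)_{n,n-1}\big)$ for $w\neq z$. If $\varphi\in C^1_c(D)$ equals $1$ near $z$, Stokes' theorem gives
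\begin{equation}\label{E:stokes}
\int_D\varphi h\,\gamma_{n,n}=(2\pi i)^nh(z)+\int_Dh\,\dbar\varphi\wedge(\mathcal U\wedge\gamma)_{n,n-1}.
\end{equation}
By approximation in $C^1$ near the support of $\varphi$, this holds for the actual forms $\eta_j/g_j$.

Now take $\varphi=\prod_j\varphi_0(\delta_j/\sigma)$, where $\varphi_0$ is smooth, vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. For fixed $z$ we have $\gamma_j^L=O(\delta_j(w)^{L-n})$. Hence the last term of \eqref{E:stokes} is $O(\sigma^{L-n-1}\|h\|_{L^1})$, and we let $\sigma\to0$.
\end{proof}

\subsection{The correction}
The kernel $T(z,w)$ is holomorphic in $z$ only near $w$. The following remedy is that of \cite{KS} and \cite{LS}, except that we do not need the corrected operator to be a projection.

\begin{proposition}\label{P:corr}
There is a continuous function $E$ on $\overline D\times\overline D$ such that $T(z,w)+E(z,w)$ is holomorphic in $z\in D$ for every $w\in D$.
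\end{proposition}

\begin{proof}
For $w\in\overline D$ define a $(0,1)$-form $F_w$ on $D^+$ as $-\dbar_zT(z,w)$ when $|z-w|>\mu/4$, and as $0$ when $|z-w|<\mu/2$. The two definitions agree on the overlap. By \eqref{E:far}, $F_w$ is smooth and $\dbar$-closed, and it depends continuously on $w$ in the supremum norm.

Let $E(\cdot,w)$ be the solution of $\dbar E=F_w$ of least norm in $L^2(D^+)$. It exists and depends linearly and boundedly on $F_w$, by H\"ormander's theorem \cite{H}. Interior estimates for $\dbar$ show that $E$ is continuous on $\overline D\times\overline D$.
\end{proof}

\section{A comparison operator}

The part played in \cite{LS} by $|g|^{-n-1}$ is taken here by
\[
\Gamma(z,w)=\frac1{V_z\big(|g_1(z,w)|,\dots,|g_N(z,w)|\big)} .
\]
By \eqref{E:size} and Proposition \ref{P:Q}, $\Gamma(z,w)\approx\Gamma(w,z)$. Also $\Gamma$ is bounded when $z$ stays in a compact subset of $D$.

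\begin{proposition}\label{P:Gamma}
The operator $\Gamma$ is bounded on $L^p(D)$ for $1<p<\infty$.
\end{proposition}

We use Schur's test in the following form. Suppose that a nonnegative kernel and its transpose both map $\delta^{-\alpha}$ to a function $O(\delta^{-\alpha})$, for all small $\alpha>0$. Then the kernel defines a bounded operator on $L^p$ for $1<p<\infty$. The proposition is therefore a consequence of the case $\kappa=0$ of the next lemma.

\begin{lemma}\label{L:schur}
If $0\le\kappa<\alpha<1/N$, then
\[
\int_D\Gamma(z,w)\prod_j|g_j(z,w)|^{\kappa}\,\delta(w)^{-\alpha}\,dV(w)\lesssim\delta(z)^{\kappa-\alpha}.
\]
\end{lemma}

\begin{proof}
Fix $z$, and divide $D$ into the sets
\[
Y_s=\{w\in D:\ s_j\le|g_j(z,w)|<2s_j\text{ for all }j\},
\]
where the $s_j$ are powers of $2$. If $Y_s$ is nonempty, then $\delta_j(z)\lesssim s_j\lesssim1$. Write $Q=Q_z(s)$. On $Y_s$ we have $\Gamma\approx1/V_z(s)$, and \eqref{E:size} gives $Y_s\subset z+C_0Q$ for some constant $C_0\geq1$. We claim that for each $j$ and $0<\epsilon<1/2$,
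\begin{equation}\label{E:sub}
\big|\{w\in Y_s:\delta_j(w)\le\epsilon s_j\}\big|\lesssim\epsilon\,V_z(s).
\end{equation}
Granting this, we have $\int_{Y_s}(s_j/\delta_j)^{N\alpha}\,dV\lesssim V_z(s)$, because $N\alpha<1$. By H\"older's inequality, $Y_s$ contributes $O(\prod s_j^{\kappa-\alpha})$ to the integral. Summing over $s_j\gtrsim\delta_j(z)$ proves the lemma.

If $s_*$ is bounded below, \eqref{E:sub} holds because $d\rho_j\ne0$ on $S_j$. So suppose that $s_*$ is small and that the set in \eqref{E:sub} contains a point $w_0$. We will find $\xi\in C_0Q$ such that
\begin{equation}\label{E:mono}
2\Re\langle\partial\rho_j(w),\xi\rangle\gtrsim s_j\qquad\text{for all }w\in z+2C_0Q .
\end{equation}
Let $C_1$ be a large constant.

Suppose first that $s_j\ge C_1s_*$. Then \eqref{E:exp} gives $|\langle\partial\rho_j(z),w_0-z\rangle|\ge s_j/4$. Take for $\xi$ the unimodular multiple of $w_0-z$ for which this pairing is positive. Replacing $\partial\rho_j(z)$ by $\partial\rho_j(w)$ changes the pairing by $O(s_*)$, so \eqref{E:mono} holds.

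Suppose next that $s_j<C_1s_*$. Then $\delta_j(z)$ is small, so the gradient of $\rho_j$ at $z$ is bounded below. Take for $\xi$ a small constant times $s_*$ times this gradient. Then $\xi\in Q$, and \eqref{E:mono} holds because $Q$ has small diameter.

Let $Y$ be the set in \eqref{E:sub}, and let $C_2$ be a large constant. By \eqref{E:mono} and convexity, the translates $Y+lC_2\epsilon\,\xi$, for integers $0\le l\le1/(C_2\epsilon)$, are pairwise disjoint. They lie in $z+2C_0Q$, and this gives \eqref{E:sub}.
\end{proof}

We now compare $T$ with $\Gamma$. Since $\eta_j\wedge\eta_j=0$,
\begin{equation}\label{E:split}
\gamma_j^L=\frac{(\delta_j+\dbar_w\eta_j)^L}{g_j^L}
-L\,\frac{(\delta_j+\dbar_w\eta_j)^{L-1}\wedge\dbar_wg_j\wedge\eta_j}{g_j^{L+1}},
\end{equation}
where $\delta_j=\delta_j(w)$. Multiplying out, we write $T=\sum_JT_J$. Here $J\subset\{1,\dots,N\}$ is the set of indices for which the second term of \eqref{E:split} is chosen.

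\begin{corollary}\label{C:T}
For each $J$ we have $|T_J(z,w)|\lesssim\Gamma(z,w)$. In particular $T$ and $T^*$ are bounded on $L^p(D)$ for $1<p<\infty$.
\end{corollary}

\begin{proof}
Measure forms at $w$ by means of the Hermitian norm
\[
|\xi|_w^2=\frac{|\xi|^2}{\delta_*(w)}+\sum_j\frac{|\langle\partial\rho_j(w),\xi\rangle|^2}{\delta_j(w)^2}.
\]
Its unit ball has volume comparable to $V(w)=V_w(\delta_1(w),\dots,\delta_N(w))$, so that $|dV|_w\approx V(w)$. Moreover $|dw_a|_w\le\delta_j^{1/2}$ and $|\partial\rho_j|_w\le\delta_j$ for every $j$.

The form $\dbar_w\eta_j$ has bounded coefficients. The forms $\eta_j-\partial\rho_j(w)$ and $\dbar_wg_j+\dbar\rho_j(w)$ have coefficients $O(|w-z|)$. Hence, by \eqref{E:re},
\[
|\dbar_w\eta_j|_w\lesssim\delta_j,\qquad |\eta_j|_w+|\dbar_wg_j|_w\lesssim(\delta_j|g_j|)^{1/2}.
\]
Both terms of \eqref{E:split} therefore have norm $O((\delta_j/|g_j|)^L)$, and
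\[
|T_J(z,w)|\lesssim V(w)^{-1}\prod_j\big(\delta_j(w)/|g_j|\big)^L .
\]
Since $L\ge2n$ and $\delta_j(w)\lesssim|g_j|$, Proposition \ref{P:Q} bounds the right side by a multiple of $\Gamma(z,w)$.
\end{proof}

\section{The skew part of $T$}\label{S:skew}

Let $A=T^*-T$. Its kernel is $\overline{T(w,z)}-T(z,w)=O(\Gamma(z,w))$. As $A$ is skew-adjoint,
\begin{equation}\label{E:L2}
\|f\|_{L^2}\le\|f+\theta Af\|_{L^2}\qquad\text{for }\theta\in\R .
\end{equation}
Fix $0<\alpha<1/(2N)$, and let $X$ be the space of measurable functions on $D$ with $\|f\|_X=\|\delta^\alpha f\|_{L^\infty}<\infty$. Each $\delta_j^{-2N\alpha}$ is integrable, so $X\subset L^2(D)$ by H\"older's inequality. By Lemma \ref{L:schur}, the operators $T$, $T^*$ and $A$ are bounded on $X$.

\begin{lemma}\label{L:key}
If the corners of $D$ are generic, then $I+A$ is invertible on $X$.
\end{lemma}

The proof occupies the rest of this section, in which the corners are assumed generic.

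\subsection{Limit domains}\label{Ss:limit}
Let $a_\nu\in D$ converge to $\zeta\in bD$, and put $d_\nu=\delta_*(a_\nu)$. We pass to a subsequence and renumber the faces so that the following hold.
\begin{itemize}
\item $\delta_1(a_\nu)=d_\nu$, and each limit $b_j=\lim d_\nu/\delta_j(a_\nu)$ exists.
\item For some $k\ge1$, $\delta_j(a_\nu)/\sqrt{d_\nu}\to0$ when $j\le k$, while $\sqrt{d_\nu}/\delta_j(a_\nu)$ has a finite limit when $j>k$.
\end{itemize}
Thus $b_1=1$, and $b_j=0$ for $j>k$.

The faces $S_1,\dots,S_k$ contain $\zeta$, so $\partial\rho_1(\zeta),\dots,\partial\rho_k(\zeta)$ are linearly independent. This is the only use of genericity. It allows us to choose bases $e^\nu_1,\dots,e^\nu_n$ of $\C^n$, converging to a basis $e_1,\dots,e_n$, such that for $j\le k$
\[
\langle\partial\rho_j(a_\nu),e_j^\nu\rangle=i,\qquad\langle\partial\rho_j(a_\nu),e_l^\nu\rangle=0\quad(l\ne j).
\]
For $(u,v)\in\C^k\times\C^{n-k}$ put
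\[
\Lambda_\nu(u,v)=a_\nu+\sum_{j\le k}\delta_j(a_\nu)\,u_je_j^\nu+\sqrt{d_\nu}\sum_{l\le n-k}v_le^\nu_{k+l}.
\]
The linear part of $\Lambda_\nu$, divided by $\sqrt{d_\nu}$, converges to the map $(u,v)\mapsto\sum v_le_{k+l}$.

Let $D^\nu=\Lambda_\nu^{-1}(D)$. Let $\delta_j^\nu$, $\eta_j^\nu$, $g_j^\nu$ be the pull-backs of $\delta_j$, $\eta_j$, $g_j$ by $\Lambda_\nu$, each divided by $\delta_j(a_\nu)$, and let $\delta^\nu=\prod\delta_j^\nu$. Let $T_J^\nu$, $A^\nu$, $\Gamma^\nu$ be the pull-backs of the corresponding kernels, multiplied by the real Jacobian of $\Lambda_\nu$. The terms of \eqref{E:split} do not change when $\delta_j$, $\eta_j$, $g_j$ are divided by the same constant. So $T_J^\nu$ is built from $\delta_j^\nu$, $\eta_j^\nu$, $g_j^\nu$ by the original formula.

From now on write $z=(u,v)$ and $w=(u',v')$. By Taylor's formula, $\delta_j^\nu$ converges in $C^2$ on compact sets to
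\[
\delta_j^\infty(z)=\begin{cases}1+2\Im u_j-b_jq_j(v),& j\le k,\\ 1-\Re\ell_j(v),& j>k.\end{cases}
\]
Here $q_j$ is a real quadratic form, and $\ell_j$ is a complex linear form, possibly zero. On any compact set the cutoff $\chi$ is eventually $1$. Hence $\eta_j^\nu$ converges, together with its first derivatives in $w$, to
\[
\eta_j^\infty=-\partial\delta_j^\infty(w)+b_j\sum_{a,b}c^j_{ab}(v_b'-v_b)\,dv'_a,
\]
for certain constants $c^j_{ab}$. In the same sense $g_j^\nu\to g_j^\infty=\langle\eta_j^\infty,w-z\rangle+\delta_j^\infty(w)$. For $j>k$ this function depends only on $v$ and $v'$. For $j\le k$,
\begin{equation}\label{E:ginf}
g_j^\infty=i(u_j'-u_j)+\delta_j^\infty(w)+p_j(v,v'),\qquad|p_j|\lesssim(|v|+|v'-v|)\,|v'-v| .
\end{equation}

Let $\Omega=\{\delta_j^\infty>0\text{ for all }j\}$ and $\delta^\infty=\prod\delta_j^\infty$. Then $0\in\Omega$, and each compact subset of $\Omega$ lies in $D^\nu$ for large $\nu$. Passing to the limit in \eqref{E:re} and \eqref{E:size}, we find on $\Omega\times\Omega$
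\begin{equation}\label{E:reinf}
\Re g_j^\infty\gtrsim\delta_j^\infty(z)+\delta_j^\infty(w)+b_j|v-v'|^2,\qquad|g_j^\infty(z,w)|\approx|g_j^\infty(w,z)| .
\end{equation}
Consequently $T_J^\nu$ and $A^\nu$ converge locally uniformly on $\Omega\times\Omega$ to kernels $T_J^\infty$ and $A^\infty$. Put
\[
K(z,w)=\sum_J\big(|T_J^\infty(z,w)|+|T_J^\infty(w,z)|\big).
\]
Lemma \ref{L:schur}, Corollary \ref{C:T} and Fatou's lemma give
\begin{equation}\label{E:K}
\int_\Omega K(z,w)\,\delta^\infty(w)^{-\alpha}\,dV(w)\lesssim\delta^\infty(z)^{-\alpha}.
\end{equation}
Since $K$ is symmetric, it is bounded on $L^2(\Omega)$. Thus $A^\infty$ is a bounded skew-adjoint operator on $L^2(\Omega)$.

\begin{proposition}\label{P:tight}
For each $z\in\Omega$,
\[
A^\nu(z,\cdot)\,(\delta^\nu)^{-\alpha}\,1_{D^\nu}\ \longrightarrow\ A^\infty(z,\cdot)\,(\delta^\infty)^{-\alpha}\,1_\Omega\qquad\text{in }L^1(\C^n).
\]
\end{proposition}

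\begin{pro of}
The convergence is uniform on compact subsets of $\Omega$, so we need only show that no mass escapes. Let
\[
G^\nu(w)=\prod_j\frac{|g_j^\nu(z,w)|^2}{\delta_j^\nu(z)\,\delta_j^\nu(w)} .
\]
Apply Lemma \ref{L:schur} with exponents $\alpha$ and $3\alpha/2$ in place of $\kappa$ and $\alpha$. After rescaling, it gives
\[
\int_{D^\nu}\Gamma^\nu(z,w)\,G^\nu(w)^{\alpha/2}\,\delta^\nu(w)^{-\alpha}\,dV(w)\lesssim\delta^\nu(z)^{-\alpha}.
\]
So the region $G^\nu>R$ contributes $O(R^{-\alpha/2})$, uniformly in $\nu$. It remains to see that, for large $\nu$, the set $\{w\in D^\nu:G^\nu(w)\le R\}$ lies in a fixed compact subset of $\Omega$. The constants below depend on $z$ and $R$.

By \eqref{E:re}, each factor of $G^\nu$ is bounded below. So on this set each factor is also bounded above, and \eqref{E:re} then gives $|g_j^\nu|\le C$ and $\delta_j^\nu(w)\ge1/C$. Taking $j=1$ in \eqref{E:size} shows that $|\Lambda_\nu w-\Lambda_\nu z|^2\le Cd_\nu$, so $v'$ is bounded. Since $|\Lambda_\nu z-a_\nu|^2\le Cd_\nu$, the same estimate \eqref{E:size} gives, for $j\le k$,
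\[
\delta_j(a_\nu)|u_j'-u_j|=|\langle\partial\rho_j(a_\nu),\Lambda_\nu w-\Lambda_\nu z\rangle|\le C\delta_j(a_\nu)+Cd_\nu .
\]
Thus $w$ is bounded, and therefore $\delta_j^\infty(w)\ge1/(2C)$ for large $\nu$.
\end{proof}

\subsection{Uniqueness on a limit domain}
In this subsection all objects live on $\Omega$, and we omit the superscript $\infty$.

\begin{proposition}\label{P:liou}
Suppose that $|f|\le\delta^{-\alpha}$ on $\Omega$, and that $f+\theta Af=0$ almost everywhere for some $\theta\in[0,1]$. Then $Af(z)=0$ for every $z\in\Omega$.
\end{proposition}

\begin{proof}
For $t\in\R^k$ write $z+t=(u+t,v)$. These translations preserve $\Omega$ and each $\delta_j$. The numerators in \eqref{E:split} are unchanged when either $z$ or $w$ is translated. Let $L_j$ be $L+1$ if $j\in J$, and $L$ otherwise. By \eqref{E:ginf},
\[
T_J(z+t,w)=T_J(z,w-t)=T_J(z,w)\prod_{j\le k}\Big(\frac{g_j}{g_j-it_j}\Big)^{L_j},\qquad g_j=g_j(z,w).
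\]
Since $\Re g_j>0$ and $L\ge2$, we conclude from this and \eqref{E:reinf} that $A$ commutes with the translations, and that
\begin{gather}
\big|\partial_t^\beta A(z+t,w)\big|_{t=0}\big|\le C_\beta\,K(z,w)\prod_{j\le k}|g_j(z,w)|^{-\beta_j},\label{E:der}\\
\int_\R A(z,w+t)\,dt_j=0\qquad(j\le k).\label{E:mean}
\end{gather}

Let $\omega_0\in C_c^\infty(\R)$ be real, even, and equal to $1$ near $0$. For $0<\sigma<1$ define $\phi_\sigma$ on $\R^k$ by
\[
\widehat{\phi_\sigma}(\xi)=\prod_{j\le k}\big(\omega_0(\sigma\xi_j)-\omega_0(\xi_j/\sigma)\big),
\]
and set $\Phi_\sigma f(z)=\int\phi_\sigma(t)f(z+t)\,dt$. The support of $\widehat{\phi_\sigma}$ is compact and misses the coordinate hyperplanes. The operator $\Phi_\sigma$ is self-adjoint and commutes with $A$. Hence $A_\sigma=\Phi_\sigma A$ is skew-adjoint on $L^2(\Omega)$. Its kernel is $\int\phi_\sigma(t)A(z+t,w)\,dt$.

\smallskip
\emph{Step 1: the kernel of $A_\sigma$ decays rapidly.} Put $H(z,w)=1+\sum_{j\le k}|g_j(z,w)|$. We claim that for every integer $M\ge1$,
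\begin{equation}\label{E:rapid}
|A_\sigma(z,w)|\le C_{\sigma,M}\int_{\R^k}(1+|t|)^{-M-k-1}\,\frac{K(z+t,w)}{H(z+t,w)^M}\,dt .
\end{equation}
Take $\omega_1\in C_c^\infty(\C)$ equal to $1$ near $0$. Split $A$ into $2^k$ pieces by inserting, for each $j\le k$, either the factor $\omega_1(g_j)$ or the factor $1-\omega_1(g_j)$. For a given piece, let $J'$ be the set of indices of the second kind. Because of the support of $\widehat{\phi_\sigma}$, we can write $\phi_\sigma=\big(\prod_{j\in J'}\partial_{t_j}^M\big)\psi$ with $\psi$ a Schwartz function. Now integrate by parts. By \eqref{E:der}, the differentiated piece is at most $CK\prod_{j\in J'}(1+|g_j|)^{-M}$. It vanishes unless $|g_j|\le C$ for all $j\le k$ outside $J'$. This proves \eqref{E:rapid}.

Next let $\lambda(z)=(1+|u|+|v|^2)^{1/2}$. Since $b_1=1$, \eqref{E:reinf} gives $|v-v'|^2\lesssim H$. Then \eqref{E:ginf} and \eqref{E:reinf} give $|u-u'|\lesssim H+|v|H^{1/2}$. Therefore $|\lambda(z)^2-\lambda(w)^2|\lesssim\lambda(z)H$, and so
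\[
|\lambda(z)-\lambda(w)|\lesssim H(z,w).
\]
Also $|\lambda(z+t)-\lambda(z)|\le|t|$. Combining these facts with \eqref{E:rapid}, we obtain
\begin{equation}\label{E:moment}
\big(1+|\lambda(z)-\lambda(w)|\big)^M|A_\sigma(z,w)|\le C_{\sigma,M}\int_{\R^k}(1+|t|)^{-k-1}K(z+t,w)\,dt .
\end{equation}
The right side is the kernel of a bounded operator on $L^2(\Omega)$.

\smallskip
\emph{Step 2: $\Phi_\sigma f=0$ for every $\sigma$.} Let $f_1=\Phi_\sigma f$. Then $|f_1|\lesssim\delta^{-\alpha}$ and $f_1+\theta Af_1=0$. Choose $\sigma'$ so small that $\widehat{\phi_{\sigma'}}=1$ on the support of $\widehat{\phi_\sigma}$. Then $\Phi_{\sigma'}f_1=f_1$, and hence
\[
f_1+\theta A_{\sigma'}f_1=0 .
\]
Each $\delta_j$ is either identically $1$ or has a nonzero constant derivative in some direction. Since $2N\alpha<1$, H\"older's inequality shows that $\lambda^{-M}\delta^{-\alpha}\in L^2(\Omega)$ for some $M$, which we fix.

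For $R\ge1$ put $m=(R+\lambda)^{-M}$ and $F=mf_1\in L^2(\Omega)$. We have
\[
\Big|\frac{m(z)}{m(w)}-1\Big|\le\frac MR\big(1+|\lambda(z)-\lambda(w)|\big)^M .
\]
By \eqref{E:moment}, the operator $A_{\sigma'}-mA_{\sigma'}m^{-1}$ has norm at most $C/R$ on $L^2(\Omega)$, with $C$ independent of $R$. The equation for $f_1$ reads
\[
F+\theta A_{\sigma'}F=\theta\,(A_{\sigma'}-mA_{\sigma'}m^{-1})F .
\]
By skew-adjointness the left side has norm at least $\|F\|_{L^2}$. Taking $R>C$ gives $F=0$.

\smallskip
\emph{Step 3: conclusion.} Suppose that $\psi\in L^1(\R^k)$ has integral zero in each variable separately. Then $\phi_\sigma*\psi\to\psi$ in $L^1$ as $\sigma\to0$. Indeed, in each variable the multiplier $\omega_0(\sigma\xi_j)$ is an approximate identity, while $\omega_0(\xi_j/\sigma)$ tends strongly to zero on functions of integral zero.

Fix $z\in\Omega$, and apply this to $A(z,\cdot)$ on each orbit of the translation group, using \eqref{E:mean}. The $L^1$ norms of the $\phi_\sigma$ are bounded, so \eqref{E:K} and dominated convergence show that $\Phi_\sigma A(z,\cdot)\to A(z,\cdot)$ in $L^1(\Omega,\delta^{-\alpha}dV)$. Since $\phi_\sigma$ is even,
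\[
Af(z)=\lim_{\sigma\to0}\int_\Omega A(z,w)\,\Phi_\sigma f(w)\,dV(w)=0 .\qedhere
\]
\end{proof}

\subsection{Proof of Lemma \ref{L:key}}
By the method of continuity it suffices to prove that
\[
\|f\|_X\le C\|f+\theta Af\|_X\qquad\text{for }f\in X,\ 0\le\theta\le1 .
\]
Suppose this fails. Then there are $f_\nu\in X$ and $\theta_\nu\to\theta$ in $[0,1]$ with $\|f_\nu\|_X=1$ and $\|f_\nu+\theta_\nu Af_\nu\|_X\to0$. For large $\nu$ we can choose $a_\nu\in D$ with
\[
\delta(a_\nu)^\alpha|Af_\nu(a_\nu)|\ge1/2 .
\]
By \eqref{E:L2}, $f_\nu\to0$ in $L^2(D)$. Hence $Af_\nu\to0$ uniformly on compact subsets of $D$, and a subsequence of $(a_\nu)$ converges to a boundary point.

Apply the construction of Section \ref{Ss:limit}, and put $f^\nu=\delta(a_\nu)^\alpha f_\nu\circ\Lambda_\nu$. The functions $(\delta^\nu)^\alpha f^\nu1_{D^\nu}$ are bounded by $1$. Along a subsequence they have a weak-$*$ limit in $L^\infty(\C^n)$, whose restriction to $\Omega$ we write as $(\delta^\infty)^\alpha f$.

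By Proposition \ref{P:tight}, $A^\nu f^\nu\to A^\infty f$ at every point of $\Omega$, and the convergence is locally bounded. Moreover $f^\nu+\theta_\nu A^\nu f^\nu\to0$ in $L^\infty$ on compact subsets of $\Omega$. Therefore
\[
|f|\le(\delta^\infty)^{-\alpha},\qquad f+\theta A^\infty f=0,\qquad|A^\infty f(0)|\ge1/2 .
\]
This contradicts Proposition \ref{P:liou}, and the lemma is proved.\qed

\section{The main theorems}

Let $B(z,w)$ be the Bergman kernel of $D$, and let $|B|$ be the operator with kernel $|B(z,w)|$. In the first two theorems $D$ is piecewise strongly pseudoconvex of class $C^2$.

\begin{theorem}\label{T:generic}
If the corners of $D$ are generic, then
\begin{equation}\label{E:main}
\int_D|B(z,w)|\,\delta(w)^{-\alpha}\,dV(w)\le C_\alpha\,\delta(z)^{-\alpha},\qquad z\in D,\quad0<\alpha<\frac1{2N}.
\end{equation}
Consequently $B$ and $|B|$ are bounded on $L^p(D)$ for $1<p<\infty$.
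\end{theorem}

\begin{theorem}\label{T:near}
With no assumption on the corners, there is $\epsilon=\epsilon(D)>0$ such that $B$ is bounded on $L^p(D)$ for $|p-2|<\epsilon$.
\end{theorem}

For real numbers $a_1>a_2$, let $D(a_1,a_2)$ be the intersection of the two balls
\[
|z'|^2+|z_n-a_j|^2<1+a_j^2,\qquad j=1,2,\qquad(z',z_n)\in\C^{n-1}\times\C .
\]
Its faces meet transversally along $\{|z|=1,\ \Re z_n=0\}$. Genericity fails only at the two points $(0,\pm i)$.

\begin{theorem}\label{T:balls}
\textup{(a)} For $n=3$ there are $a_1,a_2$ such that the Bergman projection of $D(a_1,a_2)$ is unbounded on $L^p$ for all large $p$.

\textup{(b)} There is an absolute constant $C$ with the following property. If $n\geq2$ and $a=(n-1)^{-1/2}$, the Bergman projection of $D(a,-a)\subset\C^n$ is unbounded on $L^p$ whenever $|1-2/p|>Cn^{-1/2}$.
\end{theorem}

\subsection{Proofs of Theorems \ref{T:generic} and \ref{T:near}}
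On $L^2(D)$ we have $TB=B$ by Proposition \ref{P:rep}, and $B(T+E)=T+E$ by Proposition \ref{P:corr}. The adjoint of the second identity is $T^*B=T^*+E^*(I-B)$. Since $(I+A)B=T^*B$, we arrive at the Kerzman-Stein type equation
\begin{equation}\label{E:KS}
(I+A)B=T^*+E^*(I-B).
\end{equation}
The last term maps $L^2(D)$ boundedly to $L^\infty(D)$.

Suppose the corners are generic, and let $f\in X$. The right side of \eqref{E:KS} is bounded on $X$. By Lemma \ref{L:key} there is $h\in X$ with $(I+A)h=(I+A)Bf$ and $\|h\|_X\lesssim\|f\|_X$. By \eqref{E:L2}, $h=Bf$. As $Bf$ is continuous, it follows that
\[
|Bf(z)|\lesssim\delta(z)^{-\alpha}\|f\|_X\qquad\text{for every }z\in D.
\]
For fixed $z$, choose $f$ with $|f|=\delta^{-\alpha}$ and $B(z,\cdot)f\ge0$. This gives \eqref{E:main}. Since $|B(z,w)|$ is symmetric, Schur's test completes the proof of Theorem \ref{T:generic}.

For Theorem \ref{T:near}, put $S=I-\kappa(I+A)$. By skew-adjointness,
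\[
\|S\|^2_{L^2\to L^2}\le(1-\kappa)^2+\kappa^2\|A\|^2_{L^2\to L^2},
\]
which is less than $1$ for small $\kappa>0$. By Corollary \ref{C:T}, $S$ is also bounded on $L^4$. The Riesz-Thorin theorem then gives $\|S\|_{L^p\to L^p}<1$ for $p>2$ close to $2$. For such $p$ the operator $I+A$ is invertible on $L^p$, and the right side of \eqref{E:KS} is bounded on $L^p$. The argument above, with $L^p$ in place of $X$, shows that $B$ is bounded on $L^p$. The case $p<2$ follows by duality.\qed

\subsection{Proof of Theorem \ref{T:balls}}
We transfer the problem to a strip, as is done for $n=2$ in \cite{BV}. We then locate the poles of a Fourier transform, following Barrett's treatment of the worm domain \cite{Ba}. For $|\phi|<\pi$ let
\[
r(\phi)=\min_{j=1,2}(\cos\phi+a_j\sin\phi).
\]
The set $\mathcal I=\{r>0\}$ is an interval with $0\in\mathcal I\Subset(-\pi,\pi)$. Define the entire function
\[
M(x)=\int_{\mathcal I}e^{x\phi}\,r(\phi)^{n-1}\,d\phi .
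\]

\begin{lemma}\label{L:zeros}
If the Bergman projection of $D=D(a_1,a_2)$ is bounded on $L^p$, then $M$ has no zero in the strip $|\Im x|<(n+1)|1-2/p|$.
\end{lemma}

\begin{proof}
By duality we may assume $p>2$. If $\zeta=\phi+it$ and $z_n=\tan(\zeta/2)$, then
\[
1-|z_n|^2+2a_j\Re z_n=\frac{\cos\phi+a_j\sin\phi}{|\cos(\zeta/2)|^2}.
\]
Hence $\Psi(y,\zeta)=\big(y/\cos(\zeta/2),\tan(\zeta/2)\big)$ maps
\[
D^*=\{(y,\zeta):\ \phi\in\mathcal I,\ |y|^2<r(\phi)\}
\]
biholomorphically onto $D$. Its complex Jacobian is $\frac12\cos(\zeta/2)^{-n-1}$, of modulus $\approx e^{-(n+1)|t|/2}$.

The Bergman kernel of $D^*$ with second argument at the origin is invariant under rotations of $y$. It is therefore a function $k(\zeta)$ of $\zeta$ alone. Up to a constant, $k$ is the reproducing kernel at $0$ of the Bergman space of the strip $\mathcal I+i\R$ with weight $r^{n-1}$. By the Paley-Wiener theorem, the elements of that space are the functions $\int_\R\psi(\xi)e^{\xi\zeta}d\xi$, with squared norm $2\pi\int|\psi(\xi)|^2M(2\xi)\,d\xi$. Thus, for some $c>0$,
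\begin{equation}\label{E:k}
k(it)=c\int_\R\frac{e^{i\xi t}}{M(2\xi)}\,d\xi .
\end{equation}

Now $B(\cdot,0)$ is the Bergman projection of a radial function in $C_c^\infty(D)$, so it belongs to $L^p(D)$. By the transformation law for Bergman kernels,
\[
\int_{D^*}|k(\zeta)|^p\,e^{(n+1)(p-2)|t|/2}\,dV<\infty .
\]
The mean value inequality gives $|k(it)|\lesssim e^{-\kappa|t|}$, where $2\kappa=(n+1)(1-2/p)$. By Fourier inversion in \eqref{E:k}, the function $1/M(2\xi)$ extends holomorphically to $|\Im\xi|<\kappa$. So $M(2\xi)$ cannot vanish there.
\end{proof}

To prove (a), let $n=3$ and $a_1=-\cot\sigma$ with $\sigma>0$ small, and let $a_2\to-\infty$. Then $M(x)$ converges locally uniformly to $e^{\sigma x}(\sin\sigma)^{-2}M_\sigma(x)$, where
\[
M_\sigma(x)=\int_\sigma^\pi e^{-x\psi}\sin^2\psi\,d\psi=\frac{2(1-e^{-\pi x})}{x(x^2+4)}-\frac{\sigma^3}3+O(\sigma^4)
\]
uniformly for $x$ near $4i$. The first term on the right has a simple zero at $4i$, with derivative $i\pi/24$. So $M_\sigma$ has a zero at
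\[
4i-\frac{8i}\pi\,\sigma^3+O(\sigma^4).
\]
Fix $\sigma$ so small that this zero satisfies $|\Im x|<4$. By Hurwitz's theorem, $M$ also has a zero with $|\Im x|<4$ once $-a_2$ is large. Since $n+1=4$, Lemma \ref{L:zeros} gives (a).

To prove (b), put $m=n-1$, so that $r(\phi)=\cos\phi-m^{-1/2}|\sin\phi|$. On $\mathcal I$ we have $r(\phi)\le e^{-\phi^2/2}$. By dominated convergence, as $m\to\infty$,
\[
\sqrt m\,M(\sqrt m\,x)\ \longrightarrow\ M_\infty(x)=\int_\R e^{xs}\,e^{-s^2/2-|s|}\,ds
\]
locally uniformly. The function $M_\infty$ is even and entire, of order at most $2$. If it had no zeros, Hadamard's theorem would give $M_\infty(x)=c_1e^{c_2x^2}$, and then $e^{-s^2/2-|s|}$ would be a Gaussian. So $M_\infty$ has a zero. By Hurwitz's theorem, for large $n$ the function $M$ has a zero of modulus $O(\sqrt n)$. Lemma \ref{L:zeros} gives (b) for such $n$. For the remaining $n$ the statement is empty once $C$ is large.\qed

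\section{Concluding remarks}

\subsection{Duality}
\begin{proposition}
Suppose that $D$ has generic corners, that $1<p<\infty$, and that $1/p+1/q=1$. Then $B$ projects $L^p(D)$ onto $\vartheta L^p(D)$, and the $L^2$ pairing identifies the dual of $\vartheta L^p(D)$ with $\vartheta L^q(D)$.
\end{proposition}

\begin{proof}
By Theorem \ref{T:generic}, $B$ maps $L^p$ into $\vartheta L^p$. It is the identity on $\vartheta L^p$ when $p\ge2$. For $p<2$ we must check that $\vartheta L^2$ is dense in $\vartheta L^p$.

If $h\in\vartheta L^p$, then $h=(T+E)h-Eh$, so $Eh$ is bounded and holomorphic. If bounded functions $h_l$ tend to $h$ in $L^p$, the functions $(T+E)h_l-Eh$ belong to $\vartheta L^2$ and tend to $h$ in $L^p$. The statement about the dual now follows from the Hahn-Banach theorem and the self-adjointness of $B$.
\end{proof}

\subsection{Non-generic corners}
The estimates for $T$ hold for arbitrary corners, so the failure in Theorem \ref{T:balls} comes entirely from the inversion of $I+A$. At the points $(0,\pm i)$ the two faces have the same complex normal, and the translations used in Proposition \ref{P:liou} are not available. We have not determined the exact range of $p$ in the presence of such points. Nor do we know whether they can cause $L^p$ unboundedness in $\C^2$.

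\end{document}
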